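\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}

\title[Self-joinings of smooth reparametrizations]{Self-joinings of smooth reparametrizations of linear flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether the weakly mixing smooth reparametrizations of linear flows on the two-torus are simple. They are, for every rotation number, when the roof function has regularly decaying Fourier coefficients. In contrast, over every Liouville rotation a generic smooth roof gives a flow that is not simple. We also prove that Fayad's analytic mixing flows on the three-torus are simple and prime, and do not have minimal self-joinings.
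\end{abstract}
\maketitle

\section{\textbf{Introduction}}

Furstenberg \cite{Fu} introduced joinings as a way of comparing measure-preserving systems. The self-joinings of one system record both its symmetries and its factors, and in a few cases they can be listed completely.

\begin{DEF}
A \textit{self-joining} of an ergodic flow $(T_t)$ on $(Y,\mu)$ is a $(T_t\times T_t)$-invariant probability measure on $Y\times Y$ whose two marginals are $\mu$. The flow is (2-fold) \textit{simple} if every ergodic self-joining other than $\mu\otimes\mu$ is carried by the graph of an automorphism commuting with the flow. It has \textit{minimal self-joinings} if, in addition, every such automorphism is one of the $T_t$. It is \textit{prime} if its only factors are itself and the trivial one.
\end{DEF}

Rudolph \cite{Ru} constructed the first system with minimal self-joinings. Veech \cite{Ve} isolated simplicity and described the factors of a simple system. The theory was developed by del Junco and Rudolph \cite{dJR}, who also built a rigid, simple and prime transformation by cutting and stacking \cite{dJR2}. Simplicity fails for a generic transformation \cite{Ag} and for almost every three-interval exchange \cite{CE}. For smooth flows, most positive results come from the shearing of nearby orbits, beginning with Ratner's work on horocycle flows \cite{Ra}. Fr\k{a}czek and Lema\'nczyk \cite{FL} found singular flows on the two-torus with minimal self-joinings. Zhai \cite{Zh} proved this property for typical Arnol'd flows, using the Ratner-type property of Fayad and Kanigowski \cite{FK}. In these surface flows the shear is produced by a singular point.

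This paper concerns flows with no singular point, namely smooth reparametrizations of minimal linear flows. We describe them as special flows.

\begin{DEF}
Let $x\mapsto x+\alpha$ be a minimal translation of $\T^d$ and let $f$ be a positive continuous function on $\T^d$. The \textit{special flow} $T^f$ moves the second coordinate at unit speed on $\T^d\times\R/\sim$, where $(x,u+f(x))\sim(x+\alpha,u)$. An automorphism commuting with $T^f$ is a \textit{lift of the translation by $\beta$} if it sends the orbit of $(x,0)$ to the orbit of $(x+\beta,0)$ for almost every $x$.
\end{DEF}

The case $d=1$ goes back to Kolmogorov \cite{Ko}. For Diophantine $\alpha$ and smooth $f$, the flow is conjugate to a linear one. For Liouville $\alpha$ it can be weakly mixing \cite{Sh}, and it is so for generic $f$ \cite{Fa2}. Katok \cite{Ka} showed that it is always rigid. It therefore cannot have minimal self-joinings, and the question is whether it is simple. The related problem of describing centralizers of special flows over rotations is studied in \cite{CL}. For $d=2$, Fayad constructed mixing flows with analytic roofs \cite{Fa1}. He also constructed mixing rank one flows with $C^1$ roofs \cite{Fa3}, which have minimal self-joinings by the general theory of rank one. We know of no weakly mixing flow with a $C^\infty$ roof over a rotation, and of none among the flows of \cite{Fa1}, whose self-joinings had been determined.

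Let $p_n/q_n$ be the convergents of an irrational number $\alpha$, and let $\|\cdot\|$ be the distance to $\Z$.

\begin{DEF}
A function $f\in C^\infty(\T)$ is \textit{$\alpha$-regular} if, for all large $n$,
\[
\sum_{2\le m<q_{n+1}/q_n}m^2|\hat f(mq_n)|\le \tfrac1{200}|\hat f(q_n)|.
\]
\end{DEF}

\begin{THM}\label{A}
Let $\alpha$ be irrational and let $f$ be positive and $\alpha$-regular. If
\begin{equation}\label{series}
\sum_n\frac{|\hat f(q_n)|^2}{\|q_n\alpha\|^2}=\infty,
\end{equation}
then $T^f$ is weakly mixing and simple, and every automorphism commuting with it is a lift of a rotation. Otherwise $T^f$ is isomorphic to a linear flow.
\end{THM}

The alternative between weak mixing and linearity was obtained by Fayad and Windsor \cite{FW} under a similar regularity condition. The classification of self-joinings is the new part.

The Poisson kernels, given by $\hat f(l)=b^{|l|}$ with $0<b<1$, are $\alpha$-regular for every $\alpha$. The same holds almost surely for the random analytic roof $1+\sum_{l\ge1}b^l\operatorname{Re}(\xi_le^{2\pi ilx})$, where $0<b<1/2$ and the $\xi_l$ are independent and uniform in the unit disc. Indeed, $|\xi_l|\ge 1/l$ eventually, by the Borel--Cantelli lemma. In the sense of category the answer is the opposite one.

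\begin{THM}\label{B}
Let $\alpha$ be a Liouville number. For a residual set of positive $f\in C^\infty(\T)$, the flow $T^f$ is weakly mixing and not simple. If $\limsup q_n^{-1}\log q_{n+1}=\infty$, the same holds in the Fr\'echet space of entire $1$-periodic functions that are real on $\R$.
\end{THM}

For Liouville $\alpha$, add to a positive trigonometric polynomial a small multiple of $\sum\|q_n\alpha\|\cos 2\pi q_nx$, summed over a sufficiently sparse sequence of well-approximating denominators. The result is $\alpha$-regular and satisfies \eqref{series}. So over each Liouville rotation, simple and non-simple weakly mixing flows are both dense.

The flows of \cite{Fa1} are built over the vectors $(\alpha,\alpha')$ of Yoccoz \cite{Yo}, whose denominators satisfy $q_n'\ge e^{3q_n}$ and $q_{n+1}\ge e^{3q'_n}$ for large $n$. The roof is
\begin{equation}\label{fayad}
f(x,x')=1+\sum_{n\ge n_0}\big(e^{-q_n}\cos2\pi q_nx+e^{-q'_n}\cos 2\pi q'_nx'\big),
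\end{equation}
with $n_0$ such that $f>0$.

\begin{THM}\label{C}
Fayad's mixing flows are simple, and every automorphism commuting with one of them is a lift of a translation. They do not have minimal self-joinings.
\end{THM}

\begin{COR}\label{D}
Fayad's flows are prime. A weakly mixing flow of Theorem \ref{A} is prime if and only if, for every proper subgroup $\Lambda\subset\Z^2$, the series \eqref{series} still diverges when restricted to $(p_n,q_n)\notin\Lambda$.
\end{COR}

For example, the Poisson kernel gives an analytic, rigid, simple and prime flow whenever $q_{n+1}\ge b^{-q_n}$ for all large $n$.

Ratner's property in its usual form is not available for a rigid flow, because a point and its image under a commuting automorphism close to the identity never separate. We instead follow one generic pair $(x,y)$ of a joining. When the first coordinate returns close to its initial position, the second returns up to a shift along its orbit. For a joining other than the product, this shift must avoid a fixed range of moderate sizes. If the shift grows slowly, it is governed by a lacunary series, and a moment inequality shows that the series cannot jump over the forbidden range. It therefore stays bounded, and the joining is a graph. In Fayad's flows the shift may also grow quickly. We exclude this by the pigeonhole principle, which yields two nearby pairs whose coordinates are sheared at different rates. The division into small and large shearing, and this use of repeated returns, are adapted from \cite{Zh}. Theorem \ref{B} uses the method of Chaika and Eskin \cite{CE}, who approximate averages of off-diagonal joinings by ergodic ones.

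\medskip
\noindent\textbf{Relevant Questions:} We treat only self-joinings. It would be interesting to classify the joinings of two flows of Theorem \ref{A} with different rotation numbers. We also do not know whether a mixing smooth reparametrization of a linear flow can fail to be simple.

\medskip
\noindent\textbf{Outline of Paper:} Section \ref{S2} contains the general facts on joinings. In Section \ref{S3} we bring both families of flows to a common normal form. Section \ref{S4} treats small shearing and proves Theorem \ref{A}. Section \ref{S5} treats large shearing and proves Theorem \ref{C}. Section \ref{S6} proves Corollary \ref{D} and Theorem \ref{B}.

\section{\textbf{Self-joinings}}\label{S2}

In this section $(T_t)$ is a continuous flow on a compact metric space $Y$, with an ergodic non-atomic invariant probability measure $\mu$. We write $\hat T_t=T_t\times T_t$ and $U_tF=F\circ T_t$. A point of $Y\times Y$ is \textit{$\lambda$-generic} if its forward $\hat T$-orbit equidistributes with respect to $\lambda$. The first lemma is the standard mechanism behind Ratner's argument \cite{Ra}.

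\begin{LEM}\label{sep}
Let $\lambda\ne\mu\otimes\mu$ be an ergodic self-joining. There is $r_0\in(0,1]$ with the following property. For every compact set $K$ of $\lambda$-generic points and every $a\in(0,r_0)$ there is $\eta>0$ such that
\[
(\Id\times T_r)z'\notin K\quad\text{and}\quad(T_r\times\Id)z'\notin K
\]
whenever $\operatorname{dist}(z',K)\le\eta$ and $a\le|r|\le r_0$.
\end{LEM}

\begin{proof}
The set of $r$ for which $\Id\times T_r$ preserves $\lambda$ is a closed subgroup of $\R$, and it is the same for $T_r\times\Id$. If it were $\R$, averaging over $r$ would give $\lambda=\mu\otimes\mu$. So it contains no $r$ with $0<|r|\le r_0$, for some $r_0\in(0,1]$. If the lemma failed, compactness would give such an $r$ and a point of $K$ whose image under one of the two maps lies in $K$. That image would be generic both for $\lambda$ and for the image of $\lambda$, which is impossible.
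\end{proof}

The automorphisms commuting with the flow form its \textit{centralizer}, a Polish group in the weak topology.

\begin{THM}[\cite{Ve}, \cite{dJR}]\label{veech}
Every non-trivial factor of a simple flow is the $\sigma$-algebra of sets invariant under some compact subgroup of the centralizer.
\end{THM}

The next criterion is a version of the construction in \cite{CE}.

\begin{PROP}\label{nonsimple}
Suppose that for every $r\in\R$ there is a sequence $(t_n)$ such that
\begin{equation}\label{limits}
U_{t_n}+U_{-t_n}\to U_r+U_{-r}\ \text{strongly},\qquad U_{t_n}\to\tfrac12(U_r+U_{-r})\ \text{weakly}.
\end{equation}
Then the flow is weakly mixing and not simple.
\end{PROP}

\begin{proof}
An eigenfrequency $\xi$ would satisfy $|\cos 2\pi r\xi|=1$ for all $r$, so the flow is weakly mixing. Let $J_t$ be the ergodic joining on the graph of $T_t$. By \eqref{limits}, both $J_{t_n}$ and $J_{-t_n}$ tend to $\frac12(J_r+J_{-r})$.

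For a sequence $(r_k)$ to be chosen, put $\lambda_k=\frac12(J_{r_k}+J_{-r_k})$ and $P_k=\frac12(U_{r_k}+U_{-r_k})$. Take $r_0=1$ and a function $G$ with mean zero and $\|G\|_2=1$. Its spectral measure is continuous, so $b=\|P_0G\|_2$ lies in $(0,1)$. Let $\e=\frac12\min(b,1-b)$. Let $(F_l)$ be dense in $C(Y\times Y)$, and let $M_LF=\frac1L\int_0^LF\circ\hat T_t\,dt$. We choose $r_k$ and $L_k$ inductively so that
\[
\|P_kG-P_{k-1}G\|_2<2^{-k}\e,\qquad \int|M_{L_i}F_l-\lambda_i(F_l)|\,d\lambda_k<\frac1i\quad(l\le i\le k).
\]
Let $r_k$ be a late term of the sequence associated with $r_{k-1}$. Then the first inequality holds, and the finitely many inequalities with $i<k$ persist. We may also arrange that $|J_{r_k}(F_l)-J_{-r_k}(F_l)|<1/k$ for $l\le k$. The ergodic theorem for $J_{\pm r_k}$ then provides $L_k$.

Let $\lambda$ be a limit point of $(\lambda_k)$. The conditional expectation of $F_l$ on the invariant sets of $\lambda$ is within $1/i$ of a constant in $L^1(\lambda)$, for every $i\ge l$. Hence $\lambda$ is ergodic. Its Markov operator $P$ satisfies $PG=\lim P_kG$, so $0<\|PG\|_2<1$. Thus $\lambda$ is neither the product nor a graph joining.
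\end{proof}

\section{\textbf{Lacunary time changes}}\label{S3}

We write $e(\theta)=e^{2\pi i\theta}$. For a point $u$ of a torus, $|u|$ is its distance to $0$. The notation $A\ll B$ means $A\le CB$ with an absolute constant $C$, unless another dependence is indicated, and $A\asymp B$ means $A\ll B\ll A$.

\begin{DEF}
A \textit{wave of amplitude $\nu$} is a real function of mean zero on $\T$ of the form $w(\theta)=\nu\cos2\pi(\theta+\theta_0)+E(\theta)$, where $\|E^{(l)}\|_\infty\le \nu(2\pi)^l/100$ for $l=0,1,2$.
\end{DEF}

\begin{LEM}\label{wave}
There is an absolute constant $\gamma\in(0,1)$ with the following property. For every wave $w$, every $b\in\R$ and every interval $I$ of length at most $1$, we have $|w-b|\ge\gamma\sup_I|w-b|$ on at least half of $I$.
\end{LEM}

\begin{proof}
Take $\nu=1$, so that $|w''|\le40$. Let $S=\sup_I|w-b|$, $M=\sup_I|w'|$ and $B=\{\theta\in I:|w-b|<\gamma S\}$. If $M|I|\le S/2$, then $|w-b|\ge S/2$ on $I$. So assume $S<2M|I|$.

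If $M\ge80|I|$, then $|w'|\ge M/2$ on $I$, and $|B|\le4\gamma S/M\le 8\gamma|I|$. Otherwise $S\le160|I|^2$. The circle is a union of four arcs, on each of which either $|w'|\ge4$ or $|w''|\ge4$ throughout. Hence $|B|\ll(\gamma S)^{1/2}\ll\gamma^{1/2}|I|$. A small $\gamma$ works in both cases.
\end{proof}

\noindent\textbf{Assumptions on the time change.} Let $X=\T^{d+1}$, and let $\omega=(\alpha,1)$ have rationally independent coordinates. Let $k_1,k_2,\dots\in\Z^{d+1}$ be pairwise non-proportional, with $\delta_j=k_j\cdot\omega>0$. Let $G_j$ be real trigonometric polynomials of mean zero, and put
\[
A_j=2|\hat G_j(1)|,\qquad a_j=\delta_j\|G_j'\|_\infty,\qquad g_j(x)=G_j(k_j\cdot x).
\]

\begin{DEF}\label{lac}
Suppose that $\delta_1\le\frac12$, $\delta_{j+1}\le\delta_j^2$, $\sum a_j\le\frac12$, $\sum a_j|k_j|<\infty$, and
\begin{equation}\label{harm}
\sum_{m\ge2}m^3|\hat G_j(m)|\le\tfrac1{100}|\hat G_j(1)|,\qquad \hat G_j(1)\neq0.
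\end{equation}
The associated \textit{lacunary time change} is the flow on $X$ defined by
\[
T_{\tau(x,s)}x=x+s\omega,\qquad \tau(x,s)=s+\sum_j\big[g_j(x+s\omega)-g_j(x)\big].
\]
\end{DEF}

Its generator is $\omega/\varphi$, where $\varphi=1+\sum\partial_\omega g_j$ is $C^1$ and $\frac12\le\varphi\le\frac32$. The flow has no periodic orbits, and $\mu=\varphi\,dx$ is its only invariant probability measure. It is the special flow over $\alpha$ with roof $\tau((\cdot,0),1)$.

For $c\in X$ put $\nu_j(c)=A_j|e(k_j\cdot c)-1|$. Since $|e(m\theta)-1|\le m|e(\theta)-1|$, condition \eqref{harm} shows that $G_j(\cdot+k_j\cdot c)-G_j$ is a wave of amplitude $\nu_j(c)$. Also
\begin{equation}\label{basic}
a_j\asymp A_j\delta_j,\qquad \nu_j(c)\ll\frac{a_j}{\delta_j}\|k_j\cdot c\|,\qquad |g_j(x+s\omega)-g_j(x)|\le a_j|s|.
\end{equation}

\noindent\textbf{The shear of a pair.} For $z=(x,y)\in X\times X$ write $\nu_j(z)=\nu_j(y-x)$, and define
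\[
\Delta_j(z,s)=[g_j(y+s\omega)-g_j(y)]-[g_j(x+s\omega)-g_j(x)].
\]
Their sum is $\Delta(z,s)=\tau(y,s)-\tau(x,s)$. There is a wave $w_j$ of amplitude $\nu_j(z)$ with $w_j(0)=g_j(y)-g_j(x)$ and $\Delta_j(z,s)=w_j(\delta_js)-w_j(0)$. In particular,
\begin{equation}\label{size}
|\Delta_j(z,s)|\le7\nu_j(z)\|\delta_js\|.
\end{equation}
Let $S_sz=\hat T_{\tau(x,s)}z$. This flow has the same orbits as $\hat T$, and
\begin{equation}\label{return}
S_sz=\big(x+s\omega,\ y+(s+\rho(z,s))\omega\big)=(\Id\times T_{-\Delta(z,s)})\big(z+(s\omega,s\omega)\big).
\end{equation}
The first equality defines $\rho$, which is an additive cocycle over $S$. We have $\frac12|\rho|\le|\Delta|\le\frac32|\rho|$. The last inequality in \eqref{basic} gives
\begin{equation}\label{shift}
\big|\Delta_j(S_sz,q)-\Delta_j(z,s+q)+\Delta_j(z,s)\big|\le2a_j|\rho(z,s)|.
\end{equation}
Finally, let $\lambda$ be an ergodic self-joining and $\lambda(K)>1-\e$. By the ergodic theorem and the bounds on $\varphi$, for $\lambda$-almost every $z$ and all large $L$,
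\begin{equation}\label{birk}
|\{s\in[0,L]:S_sz\notin K\}|\le3\e L.
\end{equation}

\noindent\textbf{Commuting automorphisms.} Put $\|c\|_*=(\sum\nu_j(c)^2)^{1/2}$ and
\[
\mathcal C=\{c\in X:\|c\|_*<\infty\}.
\]
This is a Polish group for the norm $|c|+\|c\|_*$, and it contains $\R\omega$. For $c\in\mathcal C$, the orthogonal series $g^c=\sum_j[g_j(\cdot+c)-g_j]$ converges in $L^2$, with $\|g^c\|_2\asymp\|c\|_*$. A subsequence of its partial sums converges on a flow-invariant set of full measure. On that set,
\[
\tau(x+c,s)-\tau(x,s)=g^c(x+s\omega)-g^c(x)\qquad\text{for all }s.
\]
It follows that
\[
\Phi_c(x)=T_{-g^c(x)}(x+c)
\]
commutes with the flow, and so preserves $\mu$. Direct substitution gives $\Phi_{c+c'}=\Phi_c\Phi_{c'}$ and $\Phi_{t\omega}=T_t$. If $\Phi_c=\Id$, then $c\in\R\omega$, and hence $c=0$. Thus $c\mapsto\Phi_c$ is an injective continuous homomorphism into the centralizer. In special flow coordinates, $\Phi_c$ is a lift of the translation by $\beta$, where $c\in(\beta,0)+\R\omega$.

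\medskip
\noindent\textbf{Assumptions on return times.}

\begin{DEF}\label{adm}
A positive sequence $(B_j)$ is \textit{admissible} if there are numbers $\ell_m\to\infty$ and sets $\mathcal R_m\subset\R$, meeting every closed interval of length $\ell_m$, such that as $m\to\infty$:
\begin{enumerate}
\item[(a)] $\displaystyle\sup_{q\in\mathcal R_m}\Big(|q\omega|+\sum_{j\le m}B_j\|\delta_jq\|\Big)\to0$;
\item[(b)] $\displaystyle\ell_m\sum_{j>m}B_j\delta_j\to0$ and $\displaystyle\sum_{j>m}B_j\delta_j/\delta_{j-1}\to0$;
\item[(c)] $\displaystyle\Big(1+\sum_{j\le m}B_j\Big)\sum_{j>m}a_j\to0$.
\end{enumerate}
\end{DEF}

We use two facts about continued fractions. First, $1/(2q_{n+1})<\|q_n\alpha\|<1/q_{n+1}$. Second, any $q_n$ consecutive integers include an integer $q$ with $\|q\alpha\|\le2/q_n$. Recall also that cohomologous roofs give isomorphic special flows. The reduction to resonant frequencies in the next lemma is classical; see \cite{Ka2,FW}.

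\begin{LEM}\label{model1}
Let $f$ be positive and $\alpha$-regular, with $\int f=1$. If \eqref{series} fails, $f$ is $L^2$-cohomologous to $1$. If \eqref{series} holds, $f$ is smoothly cohomologous to the roof of a lacunary time change for which $(2A_j)$ is admissible. Its vectors $k_j$ are of the form $\pm(q_n,-p_n)$, with $A_j\asymp|\hat f(q_n)|/\|q_n\alpha\|$, and the remaining $n$ contribute a finite amount to \eqref{series}.
\end{LEM}

\begin{proof}
Call $l\ge2$ resonant if $\|l\alpha\|\le l^{-3}$. By Legendre's theorem, the fraction with denominator $l$ nearest to $\alpha$ then reduces to a convergent $p_n/q_n$. So $l=mq_n$ and $\|l\alpha\|=m\|q_n\alpha\|$. Let $M_n$ be the set of $m$ arising in this way. Its elements satisfy $m^4q_n^3\|q_n\alpha\|\le1$, so it is finite. For large $n$ they are smaller than $q_{n+1}/q_n$, and $1\in M_n$ if $M_n\neq\emptyset$.

Fix a large $n_1$. Let $Q_1<Q_2<\cdots$ be the denominators $q_n$ with $n\ge n_1$, $M_n\ne\emptyset$ and $\hat f(q_n)\ne0$. Let $f_0$ be the part of the Fourier series of $f$ carried by $0$ and by the corresponding frequencies $\pm mq_n$, $m\in M_n$. By regularity, $f-f_0$ contains only finitely many resonant frequencies. It is therefore a smooth coboundary. The omitted terms of \eqref{series} are summable. If the list $(Q_j)$ is finite we are done, so assume it is infinite.

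For $Q_j=q_n$, let $k_j=\pm(q_n,-p_n)$, with the sign that makes $\delta_j$ positive. With the same sign, put $\hat G_j(m)=\hat f(\pm mQ_j)/(e(m\delta_j)-1)$ for $m\in M_n$, and let the other coefficients with $m>0$ vanish. Then $\tau((\cdot,0),1)=f_0$. Since $|e(m\delta_j)-1|\ge4m\delta_j$ for $m\in M_n$, regularity implies \eqref{harm}. We have $A_j\asymp|\hat f(Q_j)|/\delta_j$, so $a_j$ decays faster than any power of $Q_j$. Moreover $Q_{j+1}\ge1/(2\delta_j)$, whence $\delta_{j+1}\le Q_{j+1}^{-3}\le8\delta_j^3$. So Definition \ref{lac} applies when $n_1$ is large. If \eqref{series} fails, then $\sum A_j^2<\infty$, and $\sum g_j(\cdot,0)$ is an $L^2$ transfer function for $f_0-1$.

Take $\ell_m=2Q_{m+1}$ and $\mathcal R_m=\{q\in\Z:\|q\alpha\|\le2/Q_{m+1}\}$. For $q\in\mathcal R_m$ we have $\|\delta_jq\|\le4Q_j\delta_m$. Hence the sum in (a) is $\ll\sum_{j\le m}a_jQ_j\delta_m/\delta_j$, which tends to $0$ by dominated convergence. The quantities in (b) and (c) are $\ll\sum_{j>m}a_jQ_j$.
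\end{proof}

\begin{LEM}\label{model2}
The roof \eqref{fayad} is cohomologous to the roof of a lacunary time change of $\T^3$ in which every $G_j$ is a sinusoid and
\begin{equation}\label{scales}
\delta_{j+1}\le\delta_j^{30},\qquad \delta_j\le a_{j+1}\le\delta_{j-1}^{30}\qquad(j\ge2).
\end{equation}
The sequence $B_1=1$, $B_j=\delta_{j-1}^{-7}$ is admissible.
\end{LEM}

\begin{proof}
The numbers $1,\alpha,\alpha'$ are rationally independent \cite{Yo,Fa1}. Discard finitely many terms of \eqref{fayad}, which form a coboundary, and list the remaining $q_n,q_n'$ as $Q_1<Q_2<\cdots$. Let $k_j$ be the corresponding vector $\pm(q_n,0,-p_n)$ or $\pm(0,q_n',-p_n')$. Let $G_j$ be the sinusoid with $G_j(\theta+\delta_j)-G_j(\theta)=e^{-Q_j}\cos2\pi\theta$. Then
\[
Q_{j+1}\ge e^{3Q_j},\qquad \frac1{2Q_{j+2}}<\delta_j<\frac1{Q_{j+2}},\qquad e^{-Q_j}\le a_j\le2e^{-Q_j}.
\]
If enough terms were discarded, this gives \eqref{scales} and the conditions of Definition \ref{lac}.

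Let $\beta\in\{\alpha,\alpha'\}$ be the number with denominator $Q_m$, and let $\beta'$ be the other one. Put $\ell_m=\delta_m^{-2}$ and
\[
\mathcal R_m=\{q\in\Z:\|q\beta'\|\le3/Q_{m+1},\ \|q\beta\|\le Q_{m+1}\delta_m\}.
\]
Given $t$, take an integer $q\in[t,t+Q_{m+1}]$ with $\|q\beta'\|\le2/Q_{m+1}$. Adding $Q_mQ_{m+1}$ to $q$ moves $q\beta$ by $\pm Q_{m+1}\delta_m$ and $q\beta'$ by $\pm Q_m\delta_{m+1}$. After at most $1/(Q_{m+1}\delta_m)$ such steps we reach $\mathcal R_m$. So $\mathcal R_m$ meets $[t,t+\ell_m]$.

For $q\in\mathcal R_m$ we have $|q\omega|\ll1/Q_{m+1}$. The terms $j<m$ in (a) add up to $\ll Q_m^8/Q_{m+1}$, and the term $j=m$ is $\ll Q_{m+1}^9/Q_{m+2}$. This proves (a). Conditions (b) and (c) follow from \eqref{scales}.
\end{proof}

\section{\textbf{Small shearing}}\label{S4}

\begin{PROP}[Small shearing]\label{small}
Consider a lacunary time change with an admissible sequence $(B_j)$. Let $\lambda\neq\mu\otimes\mu$ be an ergodic self-joining such that, for $\lambda$-almost every $z$, we have $\nu_j(z)\le B_j$ for all large $j$. Then $y-x\in\mathcal C$ almost everywhere, and $\lambda$ is carried by the graph of some $\Phi_c$.
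\end{PROP}

The proof has three steps. For a point $z$ and an index $m$ we study the high part of the shear,
\[
H(s)=\sum_{j>m}\Delta_j(z,s)=\sum_{j>m}\big[w_j(\delta_js)-w_j(0)\big].
\]

\subsection{Step 1: a moment inequality}
We compare $H$ with a sum of independent variables. The resulting inequality is of the type familiar for lacunary series \cite{Zy}. For $n>m$ and $h\in[0,1]$, put
\[
H^*_{n,h}=\sum_{m<j\le n}\big[w_j(\Theta_j)-w_j(0)\big],
\]
where the $\Theta_j$ are independent, $\Theta_n$ is uniform in $[0,h]$, and the others are uniform in $\T$.

\begin{LEM}\label{moment}
There is an absolute constant $\kappa\in(0,1)$ such that the following holds for all $n>m$ and $h\in[0,1]$.
\begin{enumerate}
\item[(i)] If $v^2=\E(H^*_{n,h})^2$, then $\mathbb P\big(v/2\le|H^*_{n,h}|\le v/\sqrt\kappa\big)\ge\kappa$.
\item[(ii)] There are $L>0$ and a random time $s\in[0,3L]$ with density at most $1/L$, coupled to $H^*_{n,h}$ so that
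\[
|H(s)-H^*_{n,h}|\le14\sum_{j>m}\nu_j(z)\delta_j/\delta_{j-1}.
\]
\end{enumerate}
\end{LEM}

\begin{proof}
Write $H^*_{n,h}=Y+Z$, where $Y=\sum_{m<j<n}w_j(\Theta_j)$. The summands of $Y$ are independent and centered, with $\|w_j\|_\infty\ll\|w_j\|_2$. Hence $\|Y\|_4\ll\|Y\|_2$. The variable $Z$ is $w_n(\Theta_n)$ minus a constant, so $\|Z\|_4\ll\|Z\|_2$ by Lemma \ref{wave}. As $v^2=\|Y\|_2^2+\|Z\|_2^2$, we get $\|H^*_{n,h}\|_4\ll v$. The Paley--Zygmund inequality gives $\mathbb P(|H^*_{n,h}|\ge v/2)\ge2\kappa$ for an absolute $\kappa$. Chebyshev's inequality completes (i).

For (ii), let $V_m,\dots,V_n$ be independent, with $V_n$ uniform in $[0,h]$ and the others uniform in $[0,1]$. Set
\[
s=\sum_{l=m}^n\frac{V_l}{\delta_l},\qquad \Theta_j=\delta_j\sum_{l=j}^n\frac{V_l}{\delta_l}\bmod1,\qquad L=\max\Big(\frac h{\delta_n},\frac1{\delta_{n-1}}\Big).
\]
For $j<n$, the variable $\Theta_j$ is uniform in $\T$ conditionally on $V_{j+1},\dots,V_n$. So the $\Theta_j$ have the required joint law. One summand of $s$ is uniform on an interval of length $L$, and $s\le3L$. Finally, $\|\delta_js-\Theta_j\|\le2\delta_j/\delta_{j-1}$ for $m<j\le n$, and $\delta_js\le2\delta_j/\delta_{j-1}$ for $j>n$. It remains to use $|w_j'|\le7\nu_j(z)$.
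\end{proof}

\subsection{Step 2: a forbidden range}
Let $\lambda$ be as in Proposition \ref{small}, and let $r_0$ be given by Lemma \ref{sep}. Put
\[
\e=\kappa/40,\qquad v_0=\sqrt\kappa\,r_0/4,\qquad a=v_0/8.
\]
Choose $j_0$ and a compact set $K$ of generic points, with $\lambda(K)>1-\e$, on which $\nu_j\le B_j$ for all $j>j_0$.

\begin{LEM}\label{gap}
For $\lambda$-almost every $z$, all sufficiently large $m$ and all $L>0$,
\[
|\{s\in[0,L]:2a\le|H(s)|\le r_0/2\}|\le12\e L.
\]
\end{LEM}

\begin{proof}
Fix $z$ satisfying \eqref{birk} and $\nu_j(z)\le B_j$ for large $j$. Below, $o(1)$ refers to $m\to\infty$ and is uniform in $s$ and $L$. Write $\ell=\ell_m$. By \eqref{size} and (b), $H=o(1)$ on $[0,2\ell]$. So we may assume $L\ge2\ell$.

Choose $0=t_0<t_1<\cdots$ with $t_i\in\mathcal R_m$ for $i\ge1$ and $\ell\le t_{i+1}-t_i\le2\ell$. Write each $s\ge0$ as $s=q+s'$, where $q$ is the largest $t_i\le s$. At most $3L/(2\ell)$ of the $t_i$ lie in $[0,L]$. Apply \eqref{birk} on $[0,L]$ and on $[0,2\ell]$. For $s$ outside a subset of $[0,L]$ of measure $3\e L+9\e L$, both
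\[
z_1=S_{s'}z\qquad\text{and}\qquad S_qz_1=S_sz
\]
lie in $K$. Fix such an $s$. By (a), $|q\omega|=o(1)$. So \eqref{return} and Lemma \ref{sep} give
\begin{equation}\label{avoid}
|\Delta(z_1,q)|\notin[a,r_0].
\end{equation}

We claim that $\Delta(z_1,q)=H(s)+o(1)$. For $j\le j_0$, we have $\nu_j(z_1)\le2A_j$ and $\|\delta_jq\|\le|k_j||q\omega|$. For $j_0<j\le m$, we have $\nu_j(z_1)\le B_j$. Hence \eqref{size} and (a) show that $\sum_{j\le m}\Delta_j(z_1,q)=o(1)$. Next,
\[
|\rho(z,s')|\le2|\Delta(z,s')|\ll 1+\sum_{j\le m}B_j,
\]
with a constant depending on $z$ but not on $m$. By \eqref{shift} and (c),
\[
\sum_{j>m}\Delta_j(z_1,q)=H(s)-H(s')+o(1)=H(s)+o(1).
\]
This proves the claim, and the lemma follows from \eqref{avoid}.
\end{proof}

\subsection{Step 3: the joining is a graph}

\begin{proof}[Proof of Proposition \ref{small}]
Take $z$ and $m$ as in Lemma \ref{gap}. By (b), we may take $m$ so large that the error in Lemma \ref{moment}(ii) is less than $v_0/4$. Let $v(n,h)=\|H^*_{n,h}\|_2$, and suppose that $v(n,h)=v_0$ for some $(n,h)$. By Lemma \ref{moment}, the corresponding random time satisfies $2a\le|H(s)|\le r_0/2$ with probability at least $\kappa$. By Lemma \ref{gap} applied on $[0,3L]$, this probability is at most $36\e<\kappa$. So $v$ never takes the value $v_0$.

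Now $v(n,h)$ is continuous in $h$, and $v(m+1,0)=0$, and $v(n+1,0)=v(n,1)$. Therefore $v(n,1)<v_0$ for all $n>m$. Since waves have mean zero, this says
\[
\sum_{m<j\le n}\|w_j\|_2^2+\Big(\sum_{m<j\le n}w_j(0)\Big)^2<v_0^2 .
\]
Thus, for almost every $z=(x,y)$, we have $y-x\in\mathcal C$, and
\[
\xi(z)=\limsup_{n\to\infty}\sum_{j\le n}\big[g_j(y)-g_j(x)\big]
\]
is finite.

The identity $\tau(y,s+\rho(z,s))=\tau(x,s)$ gives $\xi(S_sz)=\xi(z)-\rho(z,s)$. By \eqref{return}, the $X$-valued function $y-x+\xi(z)\omega$ is invariant. It is therefore almost everywhere equal to a constant $c$, and $c\in\mathcal C$. So $y$ lies on the orbit of $x+c$, and $y=T_{t(z)}\Phi_c(x)$ for a measurable function $t$. As $\Phi_c$ commutes with the flow and there are no periodic orbits, $t$ is invariant, hence constant. We conclude that $y=\Phi_{c+t\omega}(x)$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
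After a constant change of speed, $\int f=1$. By Lemma \ref{model1}, it remains to treat a lacunary time change with $\sum A_j^2=\infty$ for which $(2A_j)$ is admissible. Since $\nu_j\le2A_j$ everywhere, Proposition \ref{small} applies to every ergodic self-joining other than $\mu\otimes\mu$. So the flow is simple, and its centralizer is $\{\Phi_c:c\in\mathcal C\}$.

Suppose $\mu\otimes\mu$ is not ergodic. Applying Proposition \ref{small} to its ergodic components shows that $\mathcal C$ has full Haar measure. Then $\|c\|_*$ is bounded on some set $E$ of positive measure. By the Riemann--Lebesgue lemma, $\int_E|e(k_j\cdot c)-1|^2\,dc\to2|E|$. This forces $\sum A_j^2<\infty$, a contradiction. So the flow is weakly mixing.
\end{proof}

\section{\textbf{Large shearing}}\label{S5}

In this section the flow is that of Lemma \ref{model2}, and $\lambda\neq\mu\otimes\mu$ is an ergodic self-joining. Here $(2A_j)$ is not admissible, so we need a better bound on $\nu_j$.

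Let $\e=1/100$, and let $K$ be a compact set of generic points with $\lambda(K)>1-\e^2$. Let $K'$ be the set of $z$ such that
\[
|\{t\in[0,L]:\hat T_tz\notin K\}|\le\e L\qquad\text{for all }L>0.
\]
By the maximal ergodic theorem, $\lambda(K')>1-\e$. The next lemma says that, for two nearby points of $K'$, the second coordinates cannot be sheared apart while the first coordinates stay together.

\begin{LEM}\label{detect}
The following holds for all large $i$. Suppose that $z$ and $z+(u,v)$ lie in $K'$, and that
\[
|u|,|v|\le\delta_{i-1},\qquad k_i\cdot u=0\bmod 1,\qquad \|k_{i+1}\cdot u\|,\|k_{i+1}\cdot v\|\le\delta_i .
\]
Then $\nu_i(v)<1$.
\end{LEM}

\begin{proof}
Write $z=(x,y)$. Let $z^*$ be either $(x,x+u)$ or $(y,y+v)$, and let $|s|\le3/\delta_i$. By \eqref{basic} and \eqref{size},
\[
\sum_{j\ne i}|\Delta_j(z^*,s)|\ll\sum_{j<i}a_j|k_j|\frac{\delta_{i-1}}{\delta_j}+a_{i+1}+\frac1{\delta_i}\sum_{j\ge i+2}a_j .
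\]
This tends to $0$ as $i\to\infty$, by dominated convergence and \eqref{scales}. Hence
\[
\tau(x+u,s)-\tau(x,s)=o(1),\qquad \tau(y+v,s)-\tau(y,s)=D(s)+o(1),
\]
where $D(s)=w(\delta_is)-w(0)$ for a wave $w$ of amplitude $\nu_i(v)$.

Suppose $\nu_i(v)\ge1$. Choose $L\le1/\delta_i$ with $\max_{[0,L]}|D|=r_0/2$. By Lemma \ref{wave}, $|D|\ge\gamma r_0/2$ on at least half of $[0,L]$. For $\sigma\in[0,L]$ put $t=\tau(y,\sigma)$ and $t'=\tau(y+v,\sigma)$. Define $s\in[0,3L]$ by $\tau(x,s)=t$. Then
\[
\hat T_{t'}\big(z+(u,v)\big)=(T_r\times\Id)\big(\hat T_tz+(u,v)\big),
\]
where $r=t'-\tau(x+u,s)=D(\sigma)+o(1)$. By the definition of $K'$, both $\hat T_tz$ and $\hat T_{t'}(z+(u,v))$ lie in $K$ for $\sigma$ outside a set of measure $6\e L$. So this happens for some $\sigma$ with $\gamma r_0/4\le|r|\le r_0$. For large $i$, this contradicts Lemma \ref{sep}.
\end{proof}

\begin{PROP}[Large shearing]\label{large}
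For $\lambda$-almost every $z$, we have $\nu_{i+1}(z)\le\delta_i^{-7}$ for all large $i$.
\end{PROP}

\begin{proof}
Let $z$ satisfy \eqref{birk} for the set $K'$. Suppose that $\nu=\nu_{i+1}(z)>\delta_i^{-7}$ for some large $i$. Put
\[
\zeta=\delta_{i-1},\qquad V=\zeta/\delta_i,\qquad H(s)=\sum_{j>i}\Delta_j(z,s).
\]
By \eqref{scales}, $V\ge\zeta^{-29}$ and $\sum_{j>i}a_j\le2\zeta^{30}$.

\smallskip
\textit{Choice of a time interval.} Let $P$ be the cubic Taylor polynomial of $H$ at $0$. The term $j=i+1$ of $H$ is a sinusoid of amplitude $\nu$ minus a constant. For $l=2,3,4$, the later terms contribute $\ll\delta_{i+2}^{l-1}=o(\delta_{i+1}^l)$ to $H^{(l)}$. Therefore
\[
\max\big(|H''(0)|\delta_{i+1}^{-2},\,|H'''(0)|\delta_{i+1}^{-3}\big)\gg\nu,\qquad |H^{(4)}|\ll\nu\delta_{i+1}^4 .
\]
Choose $L$ with $\max_{[0,L]}|P|=V$, and let $h=\delta_{i+1}L$. The coefficients of a cubic on $[0,1]$ are controlled by its maximum, so $\nu\min(h^2,h^3)\ll V$. As $V/\nu\le\delta_i^6$, we get
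\begin{equation}\label{taylor}
h\ll\delta_i^2,\qquad \max_{[0,L]}|H-P|\ll\nu h^4\ll Vh\ll\delta_i .
\end{equation}
Since $H(0)=0$ and $|H'|\le4\zeta^{30}$, it follows that $N=\lfloor\delta_iL\rfloor\gg\zeta^{-29}$.

\smallskip
\textit{Two nearby points of $K'$.} By \eqref{birk} and Fubini's theorem, there is $s_0\in[0,1/\delta_i)$ such that $S_sz\in K'$ for at least $N/2$ of the times $s=s_0+l/\delta_i$, $0\le l<N$. Divide $X\times X=\T^6$ into $O(\zeta^{-6})$ cubes of diameter at most $\zeta$. One cube contains $S_sz$ for $\gg\zeta^6N$ of these good times.

If $J$ is an interval of length $\zeta^{21}V$, the set $\{s\in[0,L]:P(s)\in J\}$ consists of at most three intervals. By Remez's inequality, their total length is $\ll\zeta^7L$. So this set contains $\ll\zeta^7N+1$ terms of the progression, which is much less than $\zeta^6N$. Hence there are good times $s,s'$, with $S_sz$ and $S_{s'}z$ in the same cube, such that
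\begin{equation}\label{far}
|P(s')-P(s)|>\zeta^{21}V.
\end{equation}

\smallskip
\textit{The contradiction.} Put $z_1=S_sz$, $q=s'-s\in\delta_i^{-1}\Z$ and $p=\rho(z_1,q)=\rho(z,s')-\rho(z,s)$. We have
\[
|\rho(z,s)|+|\rho(z,s')|\ll\sum_{j\le i}\frac{a_j}{\delta_j}+V=o(1/\delta_i).
\]
By \eqref{return}, $S_{s'}z=z_1+(u,v)$ with $u=q\omega$ and $v=(q+p)\omega$. Then $|u|,|v|\le\zeta$ and $k_i\cdot u=0\bmod 1$. Also $\|k_{i+1}\cdot u\|$ and $\|k_{i+1}\cdot v\|$ are at most $h+\delta_{i+1}/\delta_i\le\delta_i$. So Lemma \ref{detect} gives $\nu_i(v)<1$. Since $k_i\cdot v=\delta_ip\bmod1$ and $|\delta_ip|\le\frac12$,
\[
1>\nu_i(v)\gg a_i|p|\ge\zeta|p|.
\]
Consequently $|\Delta(z_1,q)|\ll1/\zeta$.

We now split $\Delta(z_1,q)$ into its terms. Those with $j<i$ add up to $\ll\sum_{j<i}a_j/\delta_j\le1/\zeta$. The term $j=i$ vanishes, because $\delta_iq\in\Z$. By \eqref{shift}, those with $j>i$ add up to $H(s')-H(s)+O(\zeta^{30}/\delta_i)$. Together with \eqref{taylor}, this yields
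\[
|P(s')-P(s)|\ll1/\zeta+\zeta^{29}V\ll\zeta^{28}V,
\]
which contradicts \eqref{far} for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{model2} and Proposition \ref{large}, every ergodic self-joining other than $\mu\otimes\mu$ satisfies the hypothesis of Proposition \ref{small}. So the flow is simple, with centralizer $\{\Phi_c:c\in\mathcal C\}$.

Let $c=(\alpha,0,0)$. Each $\|k_j\cdot c\|$ equals $\delta_j$ or $0$, so $\nu_j(c)\ll a_j$ and $c\in\mathcal C$. On the other hand, $c=s\omega$ in $\T^3$ would require $s\in\Z$ and $s\alpha'\in\Z$, so $s=0$, which is absurd. Thus $\Phi_c$ is not one of the $T_t$.
\end{proof}

\section{\textbf{Factors and generic roof functions}}\label{S6}

\begin{proof}[Proof of Corollary \ref{D}]
In both cases $c\mapsto\Phi_c$ is a continuous bijective homomorphism from $\mathcal C$ onto the centralizer. Both groups are Polish, so it is a homeomorphism. By Theorem \ref{veech}, a proper non-trivial factor gives a compact subgroup $F\ne\{0\}$ of $\mathcal C$. This is also a closed subgroup of $X$, and its annihilator $F^\perp$ is a proper subgroup of $\Z^{d+1}$. The function $\|c\|_*^2$ is bounded on $F$. Integrating it against the Haar measure of $F$, we find
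\begin{equation}\label{ann}
\sum_{j:\,k_j\notin F^\perp}A_j^2<\infty .
\end{equation}

For Fayad's flows, $A_j\gg\delta_{j-1}/\delta_j\to\infty$, and any four consecutive vectors $k_j$ generate $\Z^3$. So \eqref{ann} is impossible, and these flows are prime.

For the flows of Theorem \ref{A}, Lemma \ref{model1} shows that \eqref{ann} is the convergence of the restricted series, for the subgroup $\Lambda$ corresponding to $F^\perp$. Conversely, suppose the restricted series converges for some proper $\Lambda$. A subgroup of rank at most one contains at most one of the vectors $(p_n,q_n)$, so $\Lambda$ has finite index. We obtain a finite group $F\neq\{0\}$ satisfying \eqref{ann}, and then $F\subset\mathcal C$. The sets invariant under $\{\Phi_c:c\in F\}$ form a proper non-trivial factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\chi$ equal $1$ on $[0,\frac12)$ and $-1$ on $[\frac12,1)$, and let $f^{(N)}$ be the $N$-th Birkhoff sum of $f$. For $r\in\mathbb Q$ and $k\ge1$, let $\mathcal O(r,k)$ be the set of positive $f$ for which there are integers $N\ge1$, $l\ge k$ and a real number $t$ with
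\[
\|N\alpha\|+\|lN\alpha\|+\|f^{(N)}-t-r\chi(l\,\cdot)\|_2<1/k.
\]
This set is open. To see that it is dense, let $f_0$ be a positive trigonometric polynomial. Choose a trigonometric polynomial $W$ with $\|W-r\chi\|_2<1/(2k)$. Let $l$ run through denominators of $\alpha$ along which $\delta=\|l\alpha\|$ decays faster than every power of $l$. In the entire case, let it decay faster than every exponential. Put
\[
N=l\lfloor\delta^{-1/2}\rfloor,\qquad f=f_0+N^{-1}W(l\,\cdot).
\]
Then $f\to f_0$ in the relevant topology. The quantities $\|N\alpha\|$ and $\|lN\alpha\|$ are at most $N\delta$, which tends to $0$. Since $f_0-\int f_0$ is a smooth coboundary, $f_0^{(N)}-N\int f_0\to0$ uniformly. The $N$-th Birkhoff sum of $N^{-1}W(l\,\cdot)$ differs from $W(l\,\cdot)$ by at most $\|W'\|_\infty N\delta$. So $f\in\mathcal O(r,k)$ for large $l$.

Let $f$ belong to all the sets $\mathcal O(r,k)$, and let $r\in\R$. Approximating $r$ by rationals, we obtain $N_n$, $l_n\to\infty$ and $t_n$ such that
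\[
\|N_n\alpha\|\to0,\qquad\|l_nN_n\alpha\|\to0,\qquad f^{(N_n)}-t_n-r\chi_n\to0\ \text{in }L^2,
\]
where $\chi_n(x)=\chi(l_nx)$. The flow $T=T^f$ is continuous on a compact metric space, and
\begin{align*}
T_{t_n}(x,u)&=T_{u+t_n-f^{(N_n)}(x)}(x+N_n\alpha,0),\\
T_{-t_n}(x,u)&=T_{u-t_n+f^{(N_n)}(x-N_n\alpha)}(x-N_n\alpha,0).
\end{align*}
Moreover $\chi_n(\cdot-N_n\alpha)-\chi_n\to0$ in $L^2$. It follows that, for every continuous $F$,
\[
U_{\pm t_n}F=\tfrac12(U_r+U_{-r})F\pm\tfrac12\chi_n\,(U_{-r}-U_r)F+o(1)\quad\text{in }L^2 .
\]
Adding these two relations gives the first limit in \eqref{limits}. The second follows because $\chi_n\to0$ weakly. Proposition \ref{nonsimple} completes the proof.
\end{proof}

\end{document}
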